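\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\T}{\mathsf T}
\newcommand{\F}{\mathsf F}
\newcommand{\W}{\mathsf W}
\newcommand{\bP}{\mathbf P}
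\newcommand{\bW}{\mathbf W}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\BS}{\mathsf{BS}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\title[The cohomological DT crepant resolution correspondence]{The cohomological Donaldson--Thomas\\ crepant resolution correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

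\begin{document}

\begin{abstract}
We prove the crepant resolution conjecture of Bryan--Cadman--Young at the level of vanishing cycle cohomology. For a projective Calabi--Yau $3$-orbifold satisfying the hard Lefschetz condition, we consider the generating series of the vanishing cycle cohomology of its Hilbert schemes of curves, keeping track of the cohomological degree and of the class of the Hodge structure. We show that the reduced series is rational in every multi-regular curve class, and that the crepant resolution gives the same rational function. We also prove the companion formula in degree zero, and the rationality of the cohomological stable pair series of an arbitrary projective Calabi--Yau $3$-orbifold. Taking Euler characteristics recovers theorems of Beentjes--Calabrese--Rennemo and of Calabrese.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
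Let $\X$ be a projective Calabi--Yau $3$-orbifold with coarse space $X$, and let $f\colon Y\to X$ be the crepant resolution provided by the McKay correspondence. String theory predicts that $\X$ and $Y$ define equivalent theories. When $\X$ is \emph{hard Lefschetz}, meaning that the fibres of $f$ have dimension at most one, Bryan, Cadman and Young \cite{BCY} turned this prediction into a formula for Donaldson--Thomas invariants,
\begin{equation}\label{CRC}
\frac{\DT(\X)_\beta}{\DT(\X)_0}=\frac{\DT(Y)_\beta}{\DT(Y)_{\exc}}.
\end{equation}
Beentjes, Calabrese and Rennemo \cite{BCR} found that \eqref{CRC} fails as an identity of series, and proved it as an identity of rational functions. A second conjecture of \cite{BCY}, which computes the denominator $\DT(\X)_0$ in terms of $Y$, was proved by Calabrese \cite{Cal}.

A Donaldson--Thomas invariant is the Euler characteristic of the \emph{vanishing cycle cohomology} of a moduli space \cite{Beh,BBDJS}, and it is this cohomology that models the space of BPS states. One therefore wants to know whether the comparison theorems of curve counting hold before taking Euler characteristics. Davison and Ricolfi \cite{DR} refined the first of these theorems, the DT/PT correspondence \cite{Bri,Toda}, to an identity of motives along one smooth curve, and proposed a cohomological version. Their argument, like the refined computations for orbifolds and small resolutions in \cite{Moz,MN}, rests on a local model given by a quiver with potential.

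In this paper we prove \eqref{CRC} for vanishing cycle cohomology, on every projective hard Lefschetz orbifold and in every multi-regular curve class. No local model is used. As far as we know, \eqref{CRC} was not previously available in this generality for any refinement of the Euler characteristic.

\subsection{Main results}
We identify objects and numerical classes on $Y$ and on $\X$ through the McKay equivalence $\Phi$, and we fix orientation data, which exists by \cite{JU}. Each moduli space $M$ below then carries a monodromic mixed Hodge module $\varphi$ of vanishing cycles. We set
\[
[M]_{\vir}=\sum_{i\in\Z}\,\bigl[\mathrm H^i(M,\varphi)\bigr]z^i\ \in\ \mathsf R=K_0(\mathrm{MMHS})(\!(z)\!),
\]
where $\mathrm{MMHS}$ is the category of monodromic mixed Hodge structures. Unlike a virtual motive, this class remembers every Betti number and every Hodge number. We write $y\in\mathsf R$ for the class of the half Tate twist $\LL^{1/2}$, which lies in cohomological degree one.

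Let $N_0\subset N_{\leq1}$ be the groups of numerical classes generated by sheaves on $\X$ of dimension zero and at most one. A \emph{curve class} $\beta$ is a coset of $N_0$ in $N_{\leq1}$. It is \emph{multi-regular} if it lies in the group generated by sheaves of dimension at most one on $Y$. For such $\beta$, put
\[
\DT(\X)_\beta=\sum_{a\in\beta}\,[\Hilb^a(\X)]_{\vir}\,q^a,\qquad
\DT(Y)_\beta=\sum_{a\in\beta}\,[\Hilb^a(Y)]_{\vir}\,q^a.
\]
The second series for $\beta=0$ counts subschemes contracted by $f$, and is denoted $\DT(Y)_{\exc}$. In the same way, stable pairs on $\X$ \cite{PT} define a series $\PT(\X)_\beta$, and Bryan--Steinberg pairs on $Y$ \cite{BS} define a series $\BS(Y/X)_\beta$. By a \emph{denominator} we mean a finite product of binomials $1-y^kq^c$, where $k\in\Z$ and $c$ is the class of a nonzero zero-dimensional sheaf on $\X$.

\begin{thm}\label{thmA}
Let $\X$ be a projective hard Lefschetz Calabi--Yau $3$-orbifold and let $\beta$ be a multi-regular curve class. Then
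\begin{equation}\label{factorisations}
\DT(\X)_\beta=\DT(\X)_0\cdot\PT(\X)_\beta,\qquad
\DT(Y)_\beta=\DT(Y)_{\exc}\cdot\BS(Y/X)_\beta,
\end{equation}
and there is a denominator $p$ such that
\[
p\cdot\frac{\DT(\X)_\beta}{\DT(\X)_0}=p\cdot\frac{\DT(Y)_\beta}{\DT(Y)_{\exc}}
\]
and both sides are Laurent polynomials in $q$. In other words, \eqref{CRC} holds in vanishing cycle cohomology as an identity of rational functions.
\end{thm}

Taking dimensions and setting $z=-1$ gives the main theorem of \cite{BCR}. By the example in the appendix of that paper, the factor $p$ cannot be dropped. So the two sides are in general different expansions of one function, and Theorem \ref{thmA} does not come from a comparison of individual moduli spaces. It nevertheless transports information that Euler characteristics do not see.

\begin{corollary}\label{cor:purity}
In the situation of Theorem \ref{thmA}, the stable pair spaces of $\X$ have pure vanishing cycle cohomology in all classes $a\in\beta$ if and only if the same is true of the Bryan--Steinberg spaces of $Y$.
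\end{corollary}

Next we treat the second conjecture of \cite{BCY}. Let $\DT(Y)_{\pt}$ be the series of the Hilbert schemes of points of $Y$. A tilde denotes the change of variables that reverses the sign of $\ch_2$ on $Y$ and fixes $\ch_3$. The superscript $\vee$ means that the orientation data has been pulled back by derived duality (Section \ref{sec:degzero}), which does not affect Euler characteristics.

\begin{thm}\label{thmB}
For a projective hard Lefschetz Calabi--Yau $3$-orbifold $\X$ there is an identity of series
\[
\DT(\X)_0=\frac{\DT(Y)_{\exc}\cdot\widetilde{\DT}{}^\vee(Y)_{\exc}}{\DT^\vee(Y)_{\pt}}.
\]
\end{thm}

The rationality statement does not need the hard Lefschetz condition. The following is part of Theorem \ref{thm:theta}.

\begin{thm}\label{thmC}
For every projective Calabi--Yau $3$-orbifold $\X$ and every curve class $\beta$, there is a denominator $p$ such that $p\cdot\PT(\X)_\beta$ is a Laurent polynomial in $q$.
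\end{thm}

\subsection{The method and its sources}
We follow the path of stability conditions found in \cite{BCR}, inside the category introduced by Toda \cite{Toda}. The identification of the end of this path with Bryan--Steinberg pairs (Proposition \ref{prop:BS}) is due to \cite{BCR}, and our boundedness statements are variants of theirs. We give proofs of both in the form we need. Our proof of boundedness uses determinantal semi-invariants, as one does to show that quasimaps have nonnegative degree \cite{CKM}.

The argument of \cite{BCR} then passes through the motivic Hall algebra and Joyce's Poisson integration map. This route is closed to us, since Betti numbers are not additive under cutting and pasting. We replace it by three steps.
\begin{enumerate}
\item The Harder--Narasimhan strata that occur can be ordered so that each is closed in the complement of the earlier ones, and the resulting Gysin sequences split. The splitting adapts the argument of Atiyah and Bott \cite{AB}, with the integral isomorphism of Kinjo--Park--Safronov \cite{KPS} and Descombes \cite{Des} in place of the Thom isomorphism. Cohomological wall-crossing for quivers with potential is due to Davison and Meinhardt \cite{DM}. We need neither good moduli spaces nor an associative Hall product.
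\item Any orientation data is invariant under tensoring by the eighth power of a line bundle. Hence the contributions of the walls are periodic.
\item By periodicity, the partition functions in successive chambers satisfy a linear recurrence. Its two limits give both the rationality and the change of expansion.
\end{enumerate}

\subsection{Organisation of contents}
Section \ref{sec:background} collects the results that we quote, and contains step (2). In Section \ref{sec:WC} we prove the wall-crossing formula. In Section \ref{sec:rat} we establish boundedness and the recurrence, and deduce Theorem \ref{thmC}. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec:CRC}.

\section{Background material}\label{sec:background}

\subsection{The McKay equivalence}\label{sec:McKay}
A \emph{projective Calabi--Yau $3$-orbifold} is a smooth, proper, connected, three-dimensional Deligne--Mumford stack $\X$ over $\C$ with trivial generic stabiliser, such that $\omega_\X\cong\OO_\X$, $H^1(\OO_\X)=0$, and the coarse space $g\colon\X\to X$ is projective. By \cite{BKR,CT} there are a projective crepant resolution $f\colon Y\to X$ and a Fourier--Mukai equivalence
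\[
\Phi\colon\mathrm D^b(Y)\to\mathrm D^b(\X),\qquad\Phi(\OO_Y)=\OO_\X.
\]
It is defined relative to $X$. In particular it commutes with tensoring by line bundles from $X$ and with restriction to open subsets of $X$, and it is the identity over the smooth locus of $X$. We write $\Psi=\Phi^{-1}$.

Suppose that $\X$ is hard Lefschetz. Let $\T_Y\subset\Coh(Y)$ consist of the sheaves with $R^1f_*=0$, and let $\F_Y=\T_Y^\perp$. This is a torsion pair, and $f_*$ vanishes on $\F_Y$. By \cite{Cal}, $\Psi$ identifies $\Coh(\X)$ with the tilted heart
\[
\Per(Y/X)=\{G \mid H^0(G)\in\T_Y,\ H^{-1}(G)\in\F_Y,\ H^i(G)=0\text{ for }i\neq0,-1\}.
\]
The hard Lefschetz condition is not used again until Section \ref{sec:CRC}. Everything before that section applies also to $Y$, viewed as an orbifold with trivial stabilisers.

\subsection{One-dimensional sheaves}
Let $\cC=\Coh_{\leq1}(\X)$. Let $N(\X)$ be the Grothendieck group of $\X$ modulo the kernel of the Euler form $\chi$, which is antisymmetric. Fix a generating vector bundle $V$ on $\X$ \cite{OS} and a very ample line bundle $A$ on $X$. For $a\in N_{\leq1}$ put
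\[
\deg a=\chi(V,a),\qquad\partial a=a\otimes A-a\in N_0,\qquad\ell(a)=\deg\partial a.
\]
The degree of a nonzero zero-dimensional sheaf is positive. If $F$ has dimension one then $\partial F$ is the class of a nonzero zero-dimensional sheaf, so $\ell(F)>0$. The maps $\partial$ and $\ell$ vanish on $N_0$, so they are defined on curve classes. Since tensoring by $A$ preserves $\chi$ and fixes $N_0$, we have
\begin{equation}\label{orth}
\chi(\partial a,c)=0\qquad\text{for }a\in N_{\leq1},\ c\in N_0.
\end{equation}
A curve class is \emph{effective} if it contains the class of a sheaf. The next lemma is standard; see \cite{Nir}.

\begin{lemma}\label{lem:bounded}
Fix $m$, and consider only sheaves $F\in\cC$ with $\ell(F)\leq m$.
\begin{enumerate}
\item[(i)] If the $F$ are quotients of the members of a bounded family of coherent sheaves, their degrees are bounded below.
\item[(ii)] A set of such $F$ is bounded if and only if their degrees are bounded and the degrees of their subsheaves are bounded above.
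\item[(iii)] If $H^1(F')\neq0$ for all nonzero $F'\subset F$, then $\deg F$ is bounded above in terms of $m$.
\item[(iv)] The $F$ lie in finitely many curve classes.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $M=g_*\sHom(V,-)$ is exact, satisfies $\chi(M(F))=\deg F$, and preserves and detects boundedness \cite{OS}. For (i), filter $M(F)$ by boundedly many twisted structure sheaves of subschemes, and use that the arithmetic genus of a curve of bounded degree is bounded above.

Necessity in (ii) follows from (i). For sufficiency we may assume that $F$ is pure. A subsheaf $U\subset M(F)$ generates a subsheaf $F'\subset F$ for which $M(F')$ is a quotient of a sum of copies of $U\otimes A^{-k}$, with $k$ fixed. So the maximal slope of $M(F)$ is bounded above, and \cite[Thm.~3.3.7]{HL} applies.

By (ii), the sheaves that are semistable for $\deg/\ell$, with slope in $[0,1)$, are bounded. Tensoring by $A$ adds one to the slope. This gives (iv), and by Serre vanishing it shows that semistable sheaves of large slope have $H^1=0$. A sheaf as in (iii) is therefore pure with maximal slope bounded above.
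\end{proof}

We use (ii) in two ways. With $\ell$ bounded, sheaves whose degree is bounded above and whose quotients have degree bounded below form a bounded family. So do sheaves whose degree is bounded below and whose subsheaves have degree bounded above.

\subsection{Toda's category}\label{sec:Toda}
Let $\cA\subset\mathrm D^b(\X)$ be the extension closure of $\cC$ and $\OO_\X[1]$. We use the following facts from \cite{Toda,BCR}. The category $\cA$ is abelian and noetherian, and its short exact sequences are the exact triangles with terms in $\cA$. Its objects of rank zero are those of $\cC$. Its objects of rank $-1$ are the complexes $E$ whose only cohomology sheaves are
\[
H^{-1}(E)=\mathcal I_Z,\qquad H^0(E)=Q(E)\in\cC,
\]
where $Z\subset\X$ is a closed substack of dimension at most one. They form an open substack $\mathfrak A$ of the Artin stack $\mathfrak M$ of complexes without negative self-extensions. The determinant gives a splitting $\mathfrak A=\mathfrak A'\times B\Gm$, where $\mathfrak A'$ parameterises objects with trivialised determinant and $\Gm$ acts by scalars.

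For $E$ of rank $-1$ we have $[E]=e+a$, where $e=-[\OO_\X]$ and $a=[\OO_Z]+[Q(E)]$. We call $a$ the \emph{class} of $E$, and linear functions such as $\deg$ and $\ell$ are evaluated on $a$. The sheaf $Q(E)$ is the largest quotient of $E$ lying in $\cC$. We denote by $S(E)$ the largest subobject lying in $\cC$. It contains $\OO_Z$, because $\OO_Z\subset\mathcal I_Z[1]\subset E$.

\begin{lemma}\label{lem:SQ}
For each $m$ there is a constant $C$ such that all $E$ of rank $-1$ with $\ell(E)\leq m$ satisfy
\[
\deg Q(E)-C\leq\deg E\leq\deg S(E)+C.
\]
If $E$ ranges over a bounded family, so do $Q(E)$ and $S(E)$.
\end{lemma}

\begin{proof}
The first inequality is Lemma \ref{lem:bounded}(i) for $\OO_Z$. The object $E/S(E)$ has no nonzero subobject in $\cC$, so it is an extension of some $F\in\cC$ by $\OO_\X[1]$ that splits over no nonzero $F'\subset F$. Thus $H^1(F')^*=\Ext^2(F',\OO_\X)\neq0$, and Lemma \ref{lem:bounded}(iii) gives the second inequality. In a bounded family the cohomology sheaves are bounded, and $S(E)/\OO_Z$ is a subsheaf of $Q(E)$ with degree bounded below.
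\end{proof}

If $H^1(Q(E))=0$, then the extension $E/\OO_Z$ of $Q(E)$ by $\OO_\X[1]$ splits. In this case
\begin{equation}\label{honest}
E\cong[\OO_\X\to S(E)],\quad\text{with cokernel }Q(E).
\end{equation}

\subsection{Vanishing cycles and orientation data}
We identify $\mathfrak M$ with the corresponding stack on $Y$. A volume form on $Y$ gives its derived enhancement a $(-1)$-shifted symplectic structure \cite{PTVV}. An \emph{orientation} is a square root of the virtual canonical bundle. It determines a monodromic mixed Hodge module $\varphi$ on $\mathfrak M$ \cite{BBDJS,BBBJ}, for which we follow the conventions of \cite[Section 6]{BDIKP}.

An orientation induces one on the stack of graded objects, and so on pairs $(E_1,E_2)$ by way of $E_1\oplus E_2$. By \emph{orientation data} we mean an orientation of the stack of all perfect complexes on $Y$ for which this induced orientation is isomorphic to the product orientation. Orientation data exists by \cite[Thm.~4.4]{JU}. We fix one choice, and all our results hold for every choice.

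For an open substack $\cV\subset\mathfrak M$ of finite type, we define $[\cV]_{\vir}\in\mathsf R$ as in the introduction. If $\cV=\cV'\times B\Gm\subset\mathfrak A$, then $\varphi$ is the pullback of the vanishing cycle module of $\cV'$ twisted by $\LL^{1/2}$, so that
\begin{equation}\label{rigidify}
[\cV]_{\vir}=\frac{y}{1-y^2}\,[\cV']_{\vir}.
\end{equation}

The next statement is \cite[Thm.~B]{KPS}, combined with the Thom--Sebastiani theorem and the defining property of orientation data. For the version with monodromic mixed Hodge modules see \cite[Section 6.2.3]{BDIKP}.

\begin{theorem}[Integral isomorphism]\label{thm:integral}
Let $\cV_1,\cV_2,\cU\subset\mathfrak M$ be open substacks of finite type. Assume that the objects $E_i$ of $\cV_i$ have numerical class $v_i\in N(\X)$, and that all sums $E_1\oplus E_2$ lie in $\cU$. Let $\cS$ be the stack of exact triangles $E_1\to E\to E_2$, with its maps $\gr\colon\cS\to\cV_1\times\cV_2$ and $\ev\colon\cS\to\cU$. Then
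\[
\gr_*\ev^!\varphi\cong(\varphi\boxtimes\varphi)\otimes\LL^{\chi(v_2,v_1)/2}.
\]
\end{theorem}

We also use the \emph{contraction principle}: if $\sigma$ is the section of $\gr$ given by split triangles, then $\gr_*\cong\sigma^*$ on constructible complexes. It holds because rescaling the extension class contracts $\cS$ onto the image of $\sigma$; see \cite[Appendix C]{DG}.

Orientation data need not be invariant under tensoring by $A$. The next lemma is a sufficient substitute.

\begin{lemma}\label{lem:period}
For an open substack $\cV\subset\mathfrak M$ of finite type, $[\cV\otimes A^8]_{\vir}=[\cV]_{\vir}$.
\end{lemma}

\begin{proof}
Tensoring by $A$ preserves the symplectic structure and commutes with direct sums. So it carries the given orientation data to orientation data, and the two differ by a $\Z/2$-torsor. This assigns a class $\epsilon(E)\in H^1(B,\Z/2)$ to every perfect complex $E$ on $B\times Y$, for $B$ a stack of finite type, and $\epsilon$ is additive on direct sums. An exact triangle deforms over $\mathbb A^1$ to a split one, so $\epsilon$ is additive on triangles too. For the universal complex $E$ on $\cV\times Y$, the orientation and its pullback under tensoring by $A^8$ differ by
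\[
\epsilon\bigl(E\otimes(1+A+\dots+A^7)\bigr)=\epsilon\bigl(E\otimes(A-1)^7\bigr),
\]
where we reduced the polynomial modulo $2$. This vanishes because $(A-1)^4=0$ in $K_0(Y)$.
\end{proof}

From now on we replace $A$ by $A^8$, so that $[\cV\otimes A]_{\vir}=[\cV]_{\vir}$.

\section{Wall-crossing in vanishing cycle cohomology}\label{sec:WC}

\subsection{Weights and pairs}
All the torsion pairs that we need are described by linear functions.

\begin{definition}\label{def:weight}
A \emph{weight} is a homomorphism $h\colon N_{\leq1}\to\Q^k$, with $\Q^k$ ordered lexicographically, such that
\begin{enumerate}
\item[(W1)] $h(F)\neq0$ for all nonzero $F\in\cC$;
\item[(W2)] every $F\in\cC$ has a subsheaf $F^h$ that maximises $h$ among its subsheaves;
\item[(W3)] the sheaves $F^h$ are bounded when $F$ ranges over a bounded family.
\end{enumerate}
\end{definition}

Let $\T_h$ consist of the sheaves whose nonzero quotients all have $h>0$, and $\F_h$ of those whose nonzero subsheaves all have $h<0$. By maximality and (W1), $F^h\in\T_h$ and $F_h=F/F^h\in\F_h$. So $(\T_h,\F_h)$ is a torsion pair on $\cC$, and $F^h$ is unique.

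For $E\in\cA$ of rank $-1$ put $E^h=S(E)^h$ and $E_h=Q(E)_h$. Then $E^h$ is the unique maximiser of $h$ among subobjects in $\cC$, and $E_h$ is the unique minimiser among quotients in $\cC$. Following \cite{BCR}, we call $E$ an \emph{$h$-pair} if $E^h=E_h=0$, or equivalently if
\[
\Hom(\T_h,E)=0=\Hom(E,\F_h).
\]
Since $\T_h$ and $\F_h$ are closed under extensions, every $E$ of rank $-1$ has a filtration whose factors are $E^h$, an $h$-pair, and $E_h$.

\begin{example}
For $h^{\DT}=(-\ell,-\deg)$ we have $\T_h=0$, and the pairs are the objects $\mathcal I_Z[1]$. For $h^{\PT}=(-\ell,\deg)$ we have $\T_h=\Coh_0(\X)$, and by \eqref{honest} the pairs are the stable pairs. The corresponding open substacks of $\mathfrak A'$ are the Hilbert schemes and the stable pair spaces \cite{PT,BCR}.
\end{example}

\subsection{Limits of subobjects}
Let $E$ be a family of objects of $\cA$ of rank $0$ or $-1$ over a stack $B$ of finite type, and let $w\in N_{\leq1}$. Let $\Sub_w\to B$ parameterise subobjects $G\subset E_b$ with $G\in\cC$ of class $w$, that is, morphisms $G\to E_b$ with cone in $\cA$. Let $\Quot_w\to B$ parameterise quotients in $\cC$ of class $w$. These morphisms are representable, and they are of finite type by Lemmas \ref{lem:bounded} and \ref{lem:SQ}.

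\begin{lemma}\label{lem:proper}
The morphisms $\Sub_w\to B$ and $\Quot_w\to B$ are universally closed.
\end{lemma}

\begin{proof}
The space $\Quot_w$ is a Quot space of the sheaf $H^0(E)$, so it is proper \cite{OS}. The same applies to $\Sub_w$ in rank zero. In rank $-1$ we check the valuative criterion.

Let $R=\C[[t]]$ with fraction field $K$, let $E$ be a family over $R$ with special fibre $E_0$, and let $G_K\subset E_K$ be given. There is an $R$-flat coherent model $G$ of $G_K$ for which the inclusion extends to $\alpha\colon G\to E$. The extension is unique, because $\Hom(G,E_0[-1])=\Hom(G_0,H^{-1}(E_0))=0$.

Suppose that $\alpha_0\colon G_0\to E_0$ has a nonzero kernel in $\cA$, and let $G'\subset G$ be its preimage. Then $\alpha|_{G'}$ is divisible by $t$, so $\alpha$ extends to $t^{-1}G'\supsetneq G$. We must show that this process stops. If not, it gives a strictly increasing chain of models $G^{(i)}\to E$. Let $J=H^{-1}(E)$, and let $J^{(i)}$ be $H^{-1}$ of the cone of $G^{(i)}\to E$. There are exact sequences
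\[
0\to J\to J^{(i)}\to G^{(i)}\to H^0(E).
\]
The sheaf $J$ is $R$-flat since $H^{-2}(E_0)=0$. So $J^{(i)}$ is $R$-flat, and its generic fibre $H^{-1}(E_K/G_K)$ is torsion free. Hence $J^{(i)}$ is torsion free. As $J^{(i)}/J$ is supported in codimension at least two, the $J^{(i)}$ form an increasing chain in $J^{\vee\vee}$, which stabilises. The images of the $G^{(i)}$ in $H^0(E)$ also stabilise. So the $G^{(i)}$ stabilise, a contradiction.
\end{proof}

Let $h$ be a weight. By (W3) and Lemma \ref{lem:SQ}, the objects $E_b^h$ have finitely many classes $w_1,\dots,w_r$, which we number so that $h(w_1)\geq\dots\geq h(w_r)$. Let $B_i\subset B$ be the locus where $E_b^h$ has class $w_i$.

\begin{prop}\label{prop:strata}
The substack $B_{\geq i}=B_i\cup\dots\cup B_r$ is open in $B$. Over it, $\Sub_{w_i}\to B$ is a closed immersion with image $B_i$, and parameterises the subobjects $E_b^h$. The analogous statement holds for the quotients $(E_b)_h$, with the classes ordered by increasing $h$.
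\end{prop}

\begin{proof}
Suppose that $G\subset E_b$ has class $w_i$. Then either $G=E_b^h$ or $h(E_b^h)>h(w_i)$. So the image of $\Sub_{w_i}$ contains $B_i$ and lies in $B_1\cup\dots\cup B_i$. It is closed by Lemma \ref{lem:proper}, which proves openness. Over $B_{\geq i}$ only the first alternative occurs, so the morphism is injective on points. It is unramified because $\Hom(E_b^h,E_b/E_b^h)=0$. A universally closed monomorphism of finite type is a closed immersion. The proof for quotients is the same.
\end{proof}

In particular $E^h=0$ and $E_h=0$ are open conditions. We denote the stack of $h$-pairs of class $a$ by $\cP_{h,a}=P_{h,a}\times B\Gm$.

\subsection{Splitting of the Gysin sequence}
We next show that removing a stratum causes no cancellation in cohomology.

\begin{prop}\label{prop:split}
In the situation of Theorem \ref{thm:integral}, assume that one of $\cV_1,\cV_2$ lies in $\mathfrak A$ and that $\ev\colon\cS\to\cU$ is a closed immersion. Then
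\[
[\cU]_{\vir}=[\cU\setminus\cS]_{\vir}+y^{\chi(v_2,v_1)}[\cV_1]_{\vir}[\cV_2]_{\vir}.
\]
\end{prop}

\begin{proof}
Write $i=\ev$ and let $j$ be the complementary open immersion. By Theorem \ref{thm:integral} and the long exact sequence of cohomology with supports, it is enough to show that $\mathrm H(\cS,i^!\varphi)\to\mathrm H(\cU,\varphi)$ is injective. For this we may forget Hodge structures. Put $\mathcal G=i^*j_*j^*\varphi$. In view of the triangle $i^!\varphi\to i^*\varphi\to\mathcal G$, it suffices to show that the connecting map
\[
\delta\colon\mathrm H^{\bullet-1}(\cS,\mathcal G)\to\mathrm H^\bullet(\cS,i^!\varphi)
\]
is zero.

The factor lying in $\mathfrak A$ gives a splitting $\cZ=\cV_1\times\cV_2=\cZ'\times B\Gm$. Let $\pi\colon\cZ\to\cZ'$ be the projection and let $u$ generate $\mathrm H^2(B\Gm,\Q)$. By Theorem \ref{thm:integral}, $\gr_*i^!\varphi=\pi^*\psi$ for a bounded complex $\psi$ on $\cZ'$. Therefore
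\[
\pi_*\gr_*i^!\varphi=\bigoplus_{n\geq0}\psi[-2n],\qquad\mathrm H(\cS,i^!\varphi)=\mathrm H(\cZ',\psi)[u].
\]

We claim that $\mathcal K=\pi_*\gr_*\mathcal G\cong\pi_*\sigma^*\mathcal G$ is bounded. A point of $\cZ'$ gives an object $E_1\oplus E_2$ together with the subgroup $\Gm$ scaling the summand in $\mathfrak A$. By \cite{AHR} there are a $\Gm$-scheme $U$ of finite type, a fixed point $x\in U$, and a smooth morphism $[U/\Gm]\to\cU$ that sends $x$ to $E_1\oplus E_2$ and induces this inclusion on stabilisers. The fixed locus of $U$ carries a family of graded objects. Near $x$ it has two summands, which lie in $\cV_1$ and $\cV_2$. After removing a closed subset of the fixed locus, we may therefore assume that all fixed points map into $\cS$.

The preimage $U^\circ$ of $\cU\setminus\cS$ now has no fixed points, so some power of $u$ vanishes in $\mathrm H([U^\circ/\Gm],\Q)$. By smooth base change this power acts by zero on the pullback of $j_*j^*\varphi$ to $[U/\Gm]$. It then acts by zero on the equivariant cohomology of that complex at $x$, which is the stalk of $\mathcal K$. So $u$ is nilpotent on each stalk of $\mathcal K$. On the other hand, the cone of $u\colon\mathcal K[-2]\to\mathcal K$ is the bounded complex $\sigma^*\mathcal G|_{\cZ'}$. Hence $u\colon\mathcal H^k(\mathcal K)\to\mathcal H^{k+2}(\mathcal K)$ is an isomorphism for all large $k$. These sheaves must vanish, which proves the claim.

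The map $\delta$ is induced by a morphism $\mathcal K[-1]\to\bigoplus_{n\geq0}\psi[-2n]$. As $\mathcal K$ is bounded, its projection to $\bigoplus_{n>n_0}\psi[-2n]$ is zero for some $n_0$. So the image of $\delta$ consists of polynomials in $u$ of degree at most $n_0$. But $\delta$ commutes with $u$, so its image is a $\Q[u]$-submodule of $\mathrm H(\cZ',\psi)[u]$. It is therefore zero.
\end{proof}

\subsection{The wall-crossing formula}
On formal sums of monomials $q^v$, with $v\in N(\X)$ and coefficients in $\mathsf R$, we use both the ordinary product and the twisted product
\[
q^{v_1}*q^{v_2}=y^{\chi(v_2,v_1)}q^{v_1+v_2}.
\]
Let $h_+,h_-$ be weights with $\T_{h_+}\subset\T_{h_-}$. Put $\W=\T_{h_-}\cap\F_{h_+}$, and let $\cW_w\subset\mathfrak M$ be the open substack of its objects of class $w$. When the stacks involved are of finite type, we set
\[
\bP_h=\sum_a\,[P_{h,a}]_{\vir}\,q^a,\qquad\bW=\sum_w\,[\cW_w]_{\vir}\,q^w.
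\]

\begin{theorem}\label{thm:WC}
Assume that all $\cW_w$ and $\cP_{h_\pm,a}$ are of finite type, and that for each $a$ only finitely many of the stacks $\cW_w\times\cP_{h_\pm,a-w}$ are nonempty. Then
\[
\bW*(q^e\bP_{h_-})=(q^e\bP_{h_+})*\bW.
\]
\end{theorem}

\begin{proof}
Let $\cU\subset\mathfrak A$ be the open substack of objects $E$ of class $a$ with
\[
\Hom(\T_{h_+},E)=0=\Hom(E,\F_{h_-}).
\]
Objects of $\W$, $h_+$-pairs and $h_-$-pairs all satisfy these two conditions, and so do extensions between them. Conversely, let $E\in\cU$. Then $E^{h_-}$ is a subsheaf of $S(E)\in\F_{h_+}$, so it lies in $\W$, and $E/E^{h_-}$ is an $h_-$-pair. Similarly $E_{h_+}$ is a quotient of $Q(E)\in\T_{h_-}$, so it lies in $\W$, and the kernel of $E\to E_{h_+}$ is an $h_+$-pair. In particular $\cU$ is of finite type.

Apply Proposition \ref{prop:strata} to the subobjects $E^{h_-}$ over $\cU$. The stratum indexed by $w$ is the stack of all extensions of an object of $\cP_{h_-,a-w}$ by an object of $\cW_w$. Removing the strata one at a time, Proposition \ref{prop:split} gives
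\[
[\cU]_{\vir}=\sum_w y^{\chi(e+a-w,\,w)}\,[\cW_w]_{\vir}\,[\cP_{h_-,a-w}]_{\vir}.
\]
Using the quotients $E_{h_+}$ instead, we get
\[
[\cU]_{\vir}=\sum_w y^{\chi(w,\,e+a-w)}\,[\cP_{h_+,a-w}]_{\vir}\,[\cW_w]_{\vir}.
\]
Now divide by the unit in \eqref{rigidify}.
\end{proof}

\section{Rationality and change of expansion}\label{sec:rat}

Throughout this section $\theta\colon N(\X)\to\Q$ is a homomorphism. For $n\in\Z$ we put
\[
h_{\theta,n}=(\theta\partial,\ \deg-n\ell,\ -\ell),\qquad h_{\theta,\pm\infty}=(\theta\partial,\ \mp\ell,\ \deg).
\]
These functions satisfy (W1). They satisfy (W2) because, on the subsheaves of a given sheaf, $\theta\partial$ and $\ell$ take finitely many values and $\deg$ is bounded above. We check (W3) in Lemma \ref{lem:W3}. The associated torsion pairs $(\T_{\theta,n},\F_{\theta,n})$ satisfy
\[
\Coh_0(\X)\subset\T_{\theta,\infty}\subset\T_{\theta,n+1}\subset\T_{\theta,n}\subset\T_{\theta,-\infty}.
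\]
For a sheaf $F$ of dimension one, put $\zeta(F)=\theta(\partial F)/\ell(F)$. Then $\T_{\theta,\infty}$ consists of the sheaves whose one-dimensional quotients all have $\zeta>0$, and $\T_{\theta,-\infty}$ is defined in the same way by $\zeta\geq0$. For bounded $\ell$, the slope $\zeta$ takes finitely many values, by Lemma \ref{lem:bounded}(iv).

\subsection{An inequality from semi-invariants}
The slope $\zeta$ sees only the generic points of the support, so $\zeta$-semistable sheaves of a given class need not be bounded. The following inequality is what remains true.

\begin{lemma}\label{lem:positivity}
Let $F$ be a pure one-dimensional sheaf with $\ell(F)\leq m$. If $\theta(\partial F)=0$ and $\theta(\partial F')\leq0$ for all $F'\subset F$, then $\theta(F)$ is bounded above in terms of $\theta$ and $m$.
\end{lemma}

\begin{proof}
After scaling $\theta$, we can write $\theta=\chi(V_1,-)-\chi(V_2,-)$ for vector bundles $V_1,V_2$. Choose $k$ so that $g_*\sHom(V_2,V_1)\otimes A^k$ is generated by global sections $\phi_1,\dots,\phi_s$. We show by induction on $\ell(F)$ that
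\begin{equation}\label{semiinv}
\theta(F)\leq k\,\chi(V_2,\partial F).
\end{equation}
This suffices by Lemma \ref{lem:bounded}(iv).

If $F$ has a proper nonzero saturated subsheaf with $\theta\partial=0$, then this subsheaf and its quotient satisfy the hypotheses, and \eqref{semiinv} is additive. So assume that there is none. Then every map $F\to F\otimes A^j$ is zero or injective: its kernel is saturated, and both its kernel and its image have $\theta\partial\leq0$, hence $\theta\partial=0$. Thus the annihilator of $F$ in $\bigoplus_jH^0(X,A^j)$ is prime. It defines an integral curve $Z\subset X$, and the sheaves $M_i(F)=g_*\sHom(V_i,F)$ are torsion free $\OO_Z$-modules. The hypotheses now say that
\[
\rk M_1(F)=\rk M_2(F),\qquad\rk M_1(F')\leq\rk M_2(F')\quad\text{for all }F'\subset F.
\]

The $\phi_j$ give maps $M_1(F)\to M_2(F)\otimes A^k$. For a subsheaf $U\subset M_1(F)$, let $F'$ be the image of $V_1\otimes g^*U\to F$. Then $U\subset M_1(F')$. By exactness of $g_*$ and the projection formula, $M_2(F')\otimes A^k=\sum_j\phi_j(U)$. Hence $\rk\sum_j\phi_j(U)\geq\rk U$. So at the generic point of $Z$, the $\phi_j$ form a semistable representation of the Kronecker quiver with $s$ arrows, whose two vector spaces have the same dimension.

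Semistability persists over the algebraic closure of $\C(Z)$. By King's criterion \cite{King} and the determinantal description of semi-invariants \cite{DW,SvdB}, there are square matrices $T_j$ of some size $N$ such that $\sum_j\phi_j\otimes T_j$ is invertible. Its determinant is a nonzero polynomial in the entries of the $T_j$, so these can be chosen in $\C$. We obtain an injection
\[
M_1(F)^{\oplus N}\hookrightarrow(M_2(F)\otimes A^k)^{\oplus N}
\]
with cokernel of finite length. Comparing Euler characteristics gives \eqref{semiinv}.
\end{proof}

Now let $F$ be any nonzero pure one-dimensional sheaf with $\ell(F)\leq m$. Let $0=F_0\subset\dots\subset F_r=F$ be its Harder--Narasimhan filtration for $\zeta$, with pure semistable factors of slopes $\zeta_1>\dots>\zeta_r$. Applying Lemma \ref{lem:positivity} to $F_i/F_{i-1}$ and $\theta-\zeta_i\deg$, we find
\[
\theta(F)\leq C+\sum_i\zeta_i\deg(F_i/F_{i-1}),
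\]
where $C$ depends only on $\theta$ and $m$. Summation by parts gives two forms of this inequality:
\begin{align}
\theta(F)&\leq C+\zeta_1\deg F-\sum_{0<i<r}(\zeta_i-\zeta_{i+1})\deg(F/F_i),\label{abel1}\\
\theta(F)&\leq C+\zeta_r\deg F+\sum_{0<i<r}(\zeta_i-\zeta_{i+1})\deg F_i.\label{abel2}
\end{align}

\subsection{Boundedness}

\begin{lemma}\label{lem:W3}
The functions $h_{\theta,n}$ and $h_{\theta,\pm\infty}$ are weights. For $F$ in a bounded family, $F^{h_{\theta,n}}=F^{h_{\theta,\pm\infty}}$ once $\pm n$ exceeds a bound depending only on the family.
\end{lemma}

\begin{proof}
All the torsion classes contain $\Coh_0(\X)$, so we may assume that $F$ is pure. The degrees of the $F_i$ are bounded above, and then \eqref{abel2} bounds them below. So the $F_i$ are bounded. The subsheaves $G_\pm=F^{h_{\theta,\pm\infty}}$ are among the $F_i$.

The subsheaf $G=F^{h_{\theta,n}}$ satisfies $G_+\subset G\subset G_-$, and all three maximise $\theta\partial$. Comparing the second components of $h_{\theta,n}$ gives
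\[
\deg G\geq\deg G_\pm+n\bigl(\ell(G)-\ell(G_\pm)\bigr).
\]
Choose the sign to be that of $n$, so that the last term is nonnegative. Then $\deg G$ is bounded below, which gives (W3). Since $\deg G$ is also bounded above, $\ell(G)=\ell(G_\pm)$ for $\pm n\gg0$. In that case $h_{\theta,\pm\infty}(G)\geq h_{\theta,\pm\infty}(G_\pm)$, and so $G=G_\pm$.
\end{proof}

We compare all these weights with $h_{0,0}$. A sheaf lies in $\T_{0,0}$ when its nonzero quotients have positive degree, and in $\F_{0,0}$ when its subsheaves have nonpositive degree.

\begin{lemma}\label{lem:halves}
Fix $m$ and $n\in\Z$, and consider only sheaves with $\ell\leq m$.
\begin{enumerate}
\item[(a)] The function $\theta$ is bounded above on $\T_{0,0}\cap\F_{\theta,\infty}$. The sheaves in $\T_{0,0}\cap\F_{\theta,n}$ with $\theta\geq-m$ are bounded.
\item[(b)] The function $\theta$ is bounded above on $\F_{0,0}\cap\T_{\theta,-\infty}$. The sheaves in $\F_{0,0}\cap\T_{\theta,n}$ with $\theta\geq-m$ are bounded.
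\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $F$ is pure, $\zeta_1\leq0$, and all nonzero quotients have positive degree. So every term after $C$ in \eqref{abel1} is nonpositive, and $\theta(F)\leq C$. If $\theta(F)\geq-m$, each of these terms is bounded below. When $\zeta_1<0$ this bounds $\deg F$ above. When $\zeta_1=0$ it bounds $\deg(F/F_1)$ above, and $\deg F_1\leq n\ell(F_1)$ because $F\in\F_{\theta,n}$. In both cases Lemma \ref{lem:bounded}(ii) applies.

In (b), $F$ is pure, $\zeta_r\geq0$, and all subsheaves have nonpositive degree. So every term after $C$ in \eqref{abel2} is nonpositive, and each is bounded below if $\theta(F)\geq-m$. When $\zeta_r>0$ this bounds $\deg F$ below. When $\zeta_r=0$ it bounds $\deg F_{r-1}$ below, and $\deg(F/F_{r-1})>n\ell(F/F_{r-1})$ because $F\in\T_{\theta,n}$. Again Lemma \ref{lem:bounded}(ii) applies.
\end{proof}

Put $\W_n=\T_{\theta,n}\cap\F_{\theta,n+1}$.

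\begin{prop}\label{prop:finite}
\begin{enumerate}
\item[(i)] For fixed $m$ and $n\in\Z$, the $h_{\theta,n}$-pairs with $\ell\leq m$ and $\theta\geq-m$ are bounded. So are the sheaves in $\W_n$ satisfying these inequalities.
\item[(ii)] For fixed $a$, we have $\cP_{h_{\theta,n},a}=\cP_{h_{\theta,\pm\infty},a}$ for $\pm n\gg0$.
\end{enumerate}
\end{prop}

\begin{proof}
First let $E$ be an $h_{0,0}$-pair with $\ell(E)\leq m$. The sheaf $\OO_Z\subset S(E)$ lies in $\F_{0,0}$ and has degree bounded below. The sheaf $Q(E)$ lies in $\T_{0,0}$, and its degree is bounded above by Lemma \ref{lem:SQ}, since $\deg S(E)\leq0$. So both are bounded, and hence the $h_{0,0}$-pairs with $\ell\leq m$ are bounded.

An arbitrary $E$ of rank $-1$ is filtered by $E'=E^{h_{0,0}}$, an $h_{0,0}$-pair, and $E''=E_{h_{0,0}}$. If $E$ is an $h_{\theta,n}$-pair, where we allow $n=\pm\infty$, then
\[
E'\in\T_{0,0}\cap\F_{\theta,n},\qquad E''\in\F_{0,0}\cap\T_{\theta,n}.
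\]
By Lemma \ref{lem:halves}, $\theta$ is bounded above on all three factors, independently of $n$. So a lower bound for $\theta(E)$ gives one for each factor. The first part of (i) follows from Lemma \ref{lem:halves}. The second is proved in the same way, with no middle factor and with $E'\in\F_{\theta,n+1}$.

For (ii), consider all $E$ of class $a$ that are $h_{\theta,n}$-pairs for some $0\leq n\leq\infty$. Then $E''\in\F_{0,0}\cap\T_{\theta,0}$, so the $E''$ are bounded. Hence $\deg E'$ is bounded, and the $E'$ are bounded because they lie in $\T_{0,0}$. So these $E$ form one bounded family, and we apply Lemma \ref{lem:W3} to $S(E)$ and $Q(E)$. For $n\leq0$, exchange the roles of $E'$ and $E''$.
\end{proof}

\subsection{A linear recurrence}
Write $\bP_n=\bP_{h_{\theta,n}}$, let $\bW_n$ be the series of $\W_n$, and use a subscript $\beta$ for the part of a series in the curve class $\beta$. By Proposition \ref{prop:finite}(ii), each coefficient of $\bP_n$ equals that of $\bP_{\pm\infty}$ for $\pm n\gg0$.

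\begin{prop}\label{prop:recurrence}
For each curve class $\beta$ there is a denominator $p$ such that
\[
p\cdot\bP_{\infty,\beta}=p\cdot\bP_{-\infty,\beta},
\]
and this series is a finite $\Z[y^{\pm1}][N_0]$-linear combination of the $\bP_{n,\beta}$ with $n\in\Z$.
\end{prop}

\begin{proof}
Consider series supported on classes with $\ell\geq0$ that have, for each $m$, finitely many terms with $\ell\leq m$ and $\theta\geq-m$. Such series can be multiplied using $*$. By Proposition \ref{prop:finite}(i) they include $\bP_n$ and $\bW_n$, and the hypotheses of Theorem \ref{thm:WC} hold for $h_+=h_{\theta,n+1}$ and $h_-=h_{\theta,n}$. Every nonzero sheaf in $\W_n$ has $\ell>0$, so $\bW_n$ has a $*$-inverse $\bW_n'$. Thus
\begin{equation}\label{conjugation}
q^e\bP_{n+1}=\bW_n*(q^e\bP_n)*\bW_n'.
\end{equation}

We have $h_{\theta,n+1}(F\otimes A)=h_{\theta,n}(F)$, so $\W_{n+1}=\W_n\otimes A$. By Lemma \ref{lem:period} and our choice of $A$, the substitution $q^a\mapsto q^{a+\partial a}$ takes $\bW_n$ to $\bW_{n+1}$. It preserves $*$, so it also takes $\bW_n'$ to $\bW_{n+1}'$. In other words,
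\[
\bW_{n,\beta}=q^{n\partial\beta}\,\bW_{0,\beta},\qquad\bW'_{n,\beta}=q^{n\partial\beta}\,\bW'_{0,\beta}.
\]
Substitute this in \eqref{conjugation}. By \eqref{orth}, for $c\in\partial N_{\leq1}$ and $a\in N_{\leq1}$ the number $\chi(c,a)$ depends only on the curve class of $a$. So we obtain
\begin{equation}\label{difference}
\bP_{n+1,\beta}-\bP_{n,\beta}=\sum_{(\beta_1,\beta_2,\beta_3)}\mu^n\cdot\Lambda(\bP_{n,\beta_2}).
\end{equation}
The sum is over the finitely many triples of effective curve classes with sum $\beta$ and $\ell(\beta_1+\beta_3)>0$. For each triple,
\[
\Lambda(\mathbf F)=q^{-e}\bigl(\bW_{0,\beta_1}*(q^e\mathbf F)*\bW'_{0,\beta_3}\bigr),\qquad\mu=y^k\,q^{\partial\beta_1+\partial\beta_3},
\]
where $k=\chi(e+\beta_2+\beta_3,\partial\beta_1)+\chi(\partial\beta_3,e+\beta_1+\beta_2)$. There is no term quadratic in $n$ in the exponent of $y$, because $\chi(\partial\beta_3,\partial\beta_1)=0$.

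Call a monomial $y^jq^{\partial\alpha}$ a \emph{multiplier} if $\alpha$ is an effective curve class with $\ell(\alpha)>0$. Products of multipliers are multipliers. Let $\Sigma$ be the shift $n\mapsto n+1$ on sequences of series. We claim that there is a finite product $\Pi(\Sigma)=\prod_j(\Sigma-\mu_j)$, with each $\mu_j$ a multiplier, such that $(\Sigma-1)\Pi(\Sigma)$ annihilates the sequence $(\bP_{n,\beta})_{n\in\Z}$.

We argue by induction on $\ell(\beta)$. If $\ell(\beta)=0$, the sum in \eqref{difference} is empty. In general, let $\nu=y^jq^c$ be either $1$ or a multiplier. Then $\Lambda(\nu\mathbf F)=\nu'\Lambda(\mathbf F)$, where $\nu'=y^{\chi(c,\beta_1)+\chi(\beta_3,c)}\nu$. So for any sequence $\mathbf F_n$ of series as above,
\[
(\Sigma-\mu\nu')\bigl(\mu^n\Lambda(\mathbf F_n)\bigr)=\mu^{n+1}\Lambda\bigl((\Sigma-\nu)\mathbf F_n\bigr),
\]
and $\mu\nu'$ is a multiplier. By the inductive hypothesis for $\beta_2$, each term on the right of \eqref{difference} is annihilated by a product of operators $\Sigma-\mu_j$ with $\mu_j$ a multiplier. The product of all these operators is the required $\Pi$.

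By the claim, $\Pi(\Sigma)\bP_{n,\beta}$ is independent of $n$. Each of its coefficients involves finitely many coefficients of finitely many consecutive terms of the sequence. Letting $n\to\pm\infty$, we get
\[
\Pi(1)\cdot\bP_{\infty,\beta}=\bigl(\Pi(\Sigma)\bP_{n,\beta}\bigr)\big|_{n=0}=\Pi(1)\cdot\bP_{-\infty,\beta}.
\]
Finally, $p=\Pi(1)$ is a denominator.
\end{proof}

\begin{theorem}\label{thm:theta}
Let $\X$ be any projective Calabi--Yau $3$-orbifold. For every $\theta$ and every curve class $\beta$ there is a denominator $p$ such that
\[
p\cdot\bP_{h_{\theta,\infty},\beta}=p\cdot\PT(\X)_\beta,
\]
and this is a Laurent polynomial in $q$.
\end{theorem}

\begin{proof}
First take $\theta=0$. The $h_{0,\infty}$-pairs are the stable pairs, and each $\bP_{n,\beta}$ is a Laurent polynomial by Proposition \ref{prop:finite}(i). So Proposition \ref{prop:recurrence} gives a denominator whose product with $\PT(\X)_\beta$ is a Laurent polynomial.

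For general $\theta$, let $0=\gamma_0<\gamma_1<\dots<\gamma_r$ list zero and the positive values of $\zeta$ on sheaves with $\ell\leq\ell(\beta)$. Put $\theta_i=\theta-\gamma_i\deg$. On such sheaves, $\zeta>\gamma_{i-1}$ is equivalent to $\zeta\geq\gamma_i$. So in the curve class $\beta$, the $h_{\theta_{i-1},\infty}$-pairs are the $h_{\theta_i,-\infty}$-pairs. No such sheaf has $\zeta>\gamma_r$, so the $h_{\theta_r,\infty}$-pairs are the stable pairs. Apply Proposition \ref{prop:recurrence} to $\theta_1,\dots,\theta_r$, and multiply all the denominators together.
\end{proof}

This proves Theorem \ref{thmC}.

\section{The crepant resolution correspondence}\label{sec:CRC}

From now on $\X$ is hard Lefschetz. We call a sheaf on $Y$ \emph{contracted} if it is supported over finitely many points of $X$. Such a sheaf has dimension at most one. The cohomology sheaves of $\Psi G$ are contracted exactly when $G$ has zero-dimensional support. So $N_0$ is generated by the classes of contracted sheaves, and it lies in $N_{\leq1}(Y)$, where the Euler form vanishes.

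\subsection{Factoring out the points}
The following lemma applies to both $\X$ and $Y$. For a category $\W$ as in Theorem \ref{thm:WC}, put
\[
\Gamma(\W)=\frac{\sum_w[\cW_w]_{\vir}\,y^{-\chi(w)}q^w}{\sum_w[\cW_w]_{\vir}\,y^{\chi(w)}q^w},\qquad\chi(w)=\chi(\OO,w).
\]

\begin{lemma}\label{lem:commutative}
Let $h_\pm$ be weights with $\T_{h_+}\subset\T_{h_-}$, and assume that $\deg\geq0$ on $\T_{h_-}$. Let $N'\subset N_{\leq1}$ be a subgroup containing the classes of $\T_{h_-}$, and let $\beta$ be a coset of $N'$ with $\chi(N',\beta)=0$. Then
\[
\bP_{h_+,\beta}=\Gamma(\T_{h_-}\cap\F_{h_+})\cdot\bP_{h_-,\beta}.
\]
\end{lemma}

\begin{proof}
Quotients of sheaves in $\T_{h_-}$ have nonnegative degree. For bounded $\ell$, quotients of the sheaves $\OO_Z$ have degree bounded below. So for bounded $\ell$, the $h_\pm$-pairs and the sheaves in $\T_{h_-}$ have degree bounded below, and those with degree bounded above form a bounded family. Hence Theorem \ref{thm:WC} applies, and all the series have finitely many terms with $\ell$ and $\deg$ bounded above. The denominator of $\Gamma$ is invertible among such series. It remains to note that $\chi(w,e+a)=\chi(w)=-\chi(e+a,w)$ for $w\in N'$ and $a\in\beta$.
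\end{proof}

On $Y$ we take $V=\OO_Y$ and a very ample class $\omega$, so that the degree is $\chi$ and $\ell$ becomes $\ell_Y=\omega\cdot\ch_2$. Put $d=f^*A\cdot\ch_2$. It is nonnegative on sheaves of dimension at most one, and vanishes exactly on the contracted ones. The functions
\[
h^{\BS}=(-d,\ \chi,\ \ell_Y),\qquad h^{>}=(-d,\ \chi,\ -\ell_Y)
\]
are weights on $Y$; condition (W3) holds because a maximiser has $\chi\geq0$. The class $\T_{h^>}$ consists of the contracted sheaves whose nonzero quotients all have $\chi>0$.

The class $\T_f=\T_{h^{\BS}}$ consists of the contracted sheaves whose quotients all have $\chi\geq0$. These are exactly the contracted sheaves in $\T_Y$. Indeed, quotients of such a sheaf have $H^1=0$, while a nonzero contracted sheaf in $\F_Y$ has $H^0=0$ and $H^1\neq0$. By \eqref{honest}, the $h^{\BS}$-pairs are therefore the complexes $[\OO_Y\to F]$ with $\dim F\leq1$, cokernel in $\T_f$, and $\Hom(\T_f,F)=0$. These are the \emph{Bryan--Steinberg pairs} \cite{BS}.

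The only stable pair on $\X$ with class in $N_0$ is $\OO_\X[1]$. For a Bryan--Steinberg pair we have $F\in\T_Y$, since $\OO_Y\in\T_Y$. If its class lies in $N_0$ then $F\in\T_f$, and so $F=0$. As $\OO$ is rigid, it follows that $\PT(\X)_0=\BS(Y/X)_0=1$. Now apply Lemma \ref{lem:commutative} with $N'=N_0$, first to $(h^{\DT},h^{\PT})$ on $\X$ and then to $(h^{\DT},h^{\BS})$ on $Y$. The case $\beta=0$ gives
\begin{equation}\label{Gammas}
\DT(\X)_0=\Gamma(\Coh_0(\X)),\qquad\DT(Y)_{\exc}=\Gamma(\T_f),
\end{equation}
and the case of a general multi-regular $\beta$ then gives the factorisations \eqref{factorisations}.

\subsection{Bryan--Steinberg pairs on the orbifold}
For the rest of the paper we take
\[
\theta(a)=-\omega\cdot\ch_2(\Psi a),\qquad\text{so that}\quad\theta(\partial a)=-\omega\cdot f^*A\cdot c_1(\Psi a)\quad\text{for }a\in N_{\leq1}.
\]

\begin{lemma}\label{lem:signs}
Let $G\in\cC$.
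\begin{enumerate}
\item[(i)] If $\Psi G$ is a sheaf, then for every $G'\subset G$ the object $\Psi G'$ is a sheaf and $\theta(\partial G')\leq0$.
\item[(ii)] If $H^0(\Psi G)$ is contracted, then $G\in\T_{\theta,\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Per(Y/X)$ the functor $H^{-1}$ is left exact and $H^0$ is right exact. No surface $D\subset Y$ is contracted to a point, so $\omega\cdot f^*A\cdot D>0$. This proves (i).

The hypothesis of (ii) passes to quotients. So it is enough to show that $\theta(\partial G)>0$ unless $G$ is zero-dimensional. We have $\theta(\partial G)=\omega\cdot f^*A\cdot c_1(H^{-1}(\Psi G))\geq0$. If equality holds, then $H^{-1}(\Psi G)$ has dimension at most one. As its direct image vanishes, it is contracted, and so $G$ is zero-dimensional.
\end{proof}

\begin{prop}[cf.~\cite{BCR}]\label{prop:BS}
In a multi-regular curve class, $\Phi$ identifies Bryan--Steinberg pairs with $h_{\theta,\infty}$-pairs.
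\end{prop}

\begin{proof}
Let $I=[\OO_Y\to F]$ be a Bryan--Steinberg pair. Since $F\in\T_Y$, we have $\Phi F\in\cC$. So $E=\Phi I=[\OO_\X\to\Phi F]$ lies in $\cA$, and $S(E)=\Phi F$. A zero-dimensional subsheaf of $\Phi F$ corresponds to an object of $\T_f$ mapping to $F$, so it is zero. Together with Lemma \ref{lem:signs}(i), this gives $S(E)\in\F_{\theta,\infty}$. The sheaf $H^0(\Psi Q(E))$ is the cokernel of $\OO_Y\to F$, so $Q(E)\in\T_{\theta,\infty}$ by Lemma \ref{lem:signs}(ii). Thus $E$ is an $h_{\theta,\infty}$-pair.

Conversely, let $E$ be an $h_{\theta,\infty}$-pair of multi-regular class, and put $I=\Psi E$. The object $\Psi\mathcal I_Z$ is a subobject of $\OO_Y$ in $\Per(Y/X)$, so it is a sheaf. Hence $I$ has cohomology only in degrees $-1$ and $0$, and $H^0(I)=H^0(\Psi Q(E))$. Now $\Phi H^0(I)$ is a quotient of $Q(E)\in\T_{\theta,\infty}$, and it has $\theta\partial\leq0$ by Lemma \ref{lem:signs}(i). So it is zero-dimensional, and $H^0(I)\in\T_f$.

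Let $J=H^{-1}(I)$, and let $J_t\subset J$ be its torsion subsheaf, which is supported over the singular locus of $X$. If $J'\subset J_t$ lies in $\T_Y$, then $\Phi J'\in\cC$ and
\[
\Hom(J',J)=\Hom(J'[1],I)=\Hom(\Phi J',\mathcal I_Z)=0.
\]
So $J_t\in\F_Y$. By Lemma \ref{lem:signs}(ii), $\Phi(J_t[1])\in\T_{\theta,\infty}$, and therefore
\[
\Hom(J_t,J)=\Hom(\Phi(J_t[1]),E)=0.
\]
Thus $J$ is torsion free. Its double dual is $\OO_Y(D)$ for an $f$-exceptional divisor $D$. The class of $E$ is multi-regular, so $D$ is numerically trivial, and $D=0$ by the negativity lemma. So $J$ is the ideal of a subscheme of dimension at most one, and $I$ is an object of rank $-1$ in Toda's category on $Y$. Finally, $\Hom(\T_f,I)=0$ because $\Phi\T_f\subset\Coh_0(\X)\subset\T_{\theta,\infty}$. Hence $I$ is an $h^{\BS}$-pair.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
The factorisations \eqref{factorisations} were proved above. By Proposition \ref{prop:BS}, Bryan--Steinberg pairs and $h_{\theta,\infty}$-pairs of class $a\in\beta$ form the same open substack of $\mathfrak M$. So $\BS(Y/X)_\beta=\bP_{h_{\theta,\infty},\beta}$, and the rest of the statement is Theorem \ref{thm:theta}.\qed

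\begin{proof}[Proof of Corollary \ref{cor:purity}]
Let $\rho\colon\mathsf R\to\mathsf R$ be the projection that discards the terms $[H]z^i$ with $H$ simple of weight $i$. It is $\Z[y^{\pm1}]$-linear, and $M$ has pure vanishing cycle cohomology exactly when $\rho[M]_{\vir}=0$. Theorem \ref{thmA} gives
\[
p\cdot\rho\,\PT(\X)_\beta=p\cdot\rho\,\BS(Y/X)_\beta.
\]
By the proof of Lemma \ref{lem:commutative}, each of the two series has well-ordered support for some translation invariant total order on $N(\X)$. On $\X$ we order first by $\deg$, and on $Y$ first by $\ell_Y$ and then by $\chi$. Looking at lowest terms, we see that a denominator annihilates no nonzero series of this kind. So one of the two series vanishes if and only if the other does.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}\label{sec:degzero}
Let $\mathbb D=R\sHom(-,\OO_Y)[3]$. It reverses the sign of $\ch_2$ and fixes $\ch_3$. It induces an involution of the stack of perfect complexes that commutes with direct sums and reverses the sign of the symplectic form, which is the transgression of $\ch_2$ of the universal complex \cite{PTVV}. So the pullback of our orientation data under $\mathbb D$ is orientation data for the opposite volume form. This is the data indicated by the superscript $\vee$, and by definition $[\cV]^\vee_{\vir}=[\mathbb D\cV]_{\vir}$.

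Let $\T'\subset\Coh_0(\X)$ consist of the objects $\Phi(F[1])$ with $F\in\F_Y$ contracted. By Section \ref{sec:McKay}, $(\T',\Phi\T_f)$ is a torsion pair on $\Coh_0(\X)$. The function $\theta$ is positive on nonzero objects of $\T'$, and nonpositive on $\Phi\T_f$. So $\T'=\T_{h'}$ for the weight $h'=(-\ell,\theta,-\deg)$. Apply Lemma \ref{lem:commutative} on $\X$ to $(h^{\DT},h')$ and to $(h',h^{\PT})$, with $\beta=N'=N_0$. Using \eqref{Gammas}, we find
\[
\DT(\X)_0=\Gamma(\T')\cdot\Gamma(\T_f)=\Gamma(\T')\cdot\DT(Y)_{\exc}.
\]

It remains to compute $\Gamma(\T')$. On $Y$, the category $\W^>=\T_{h^>}\cap\F_{h^{\PT}}$ consists of the pure one-dimensional contracted sheaves whose nonzero quotients have $\chi>0$. The duality $\mathcal Ext^2(-,\OO_Y)$ identifies these with the contracted sheaves whose nonzero subsheaves have $\chi<0$, that is, with the contracted sheaves in $\F_Y$. Therefore $\T'=\Phi\mathbb D\W^>$, and
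\[
\Gamma(\T')=\widetilde\Gamma^\vee(\W^>).
\]
An $h^>$-pair with class in $N_0$ has the form $[\OO_Y\to F]$ by \eqref{honest}, with $F\in\F_{h^>}$ contracted. Every nonzero contracted quotient of $\OO_Y$ has $H^1=0$, and so has $\chi>0$. Thus the image and the cokernel of $\OO_Y\to F$ both lie in $\T_{h^>}$, which forces $F=0$. Now apply Lemma \ref{lem:commutative} on $Y$, with the dual orientation data, to $(h^{\DT},h^{\PT})$ and to $(h^{\PT},h^>)$. Since $\Gamma^\vee(\Coh_0(Y))=\DT^\vee(Y)_{\pt}$, this gives
\[
\DT^\vee(Y)_{\exc}=\DT^\vee(Y)_{\pt}\cdot\Gamma^\vee(\W^>).
\]
The change of variables denoted by the tilde fixes $\DT^\vee(Y)_{\pt}$, so the three displayed identities prove the theorem.\qed

\section{Further directions}

We close with two problems that we have not solved.

Our identities hold in $\mathsf R$. They determine the semisimplified Hodge structure in each cohomological degree, but they do not provide canonical maps. The recurrence of Proposition \ref{prop:recurrence} suggests that the factors of $p$ should come from operators on cohomology, and that the two sides of Theorem \ref{thmA} should be the classes of quasi-isomorphic Koszul complexes.

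Theorem \ref{thm:theta} holds without the hard Lefschetz condition, but Proposition \ref{prop:BS} uses it in an essential way. When $f$ contracts a surface to a point, $\Coh(\X)$ is no longer a single tilt of $\Coh(Y)$, and the Euler form on $N_0$ is nonzero. A comparison with $Y$ would then require crossing further walls, whose contributions do not commute.

\begin{thebibliography}{99}

\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem{AB} M.~F. Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983), 523--615.

\bibitem{BCR} S.~V. Beentjes, J.~Calabrese and J.~V. Rennemo, \emph{A proof of the Donaldson--Thomas crepant resolution conjecture}, Invent. Math. \textbf{229} (2022), 451--562.

\bibitem{Beh} K.~Behrend, \emph{Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. \textbf{170} (2009), 1307--1338.

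\bibitem{BBBJ} O.~Ben-Bassat, C.~Brav, V.~Bussi and D.~Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. \textbf{19} (2015), 1287--1359.

\bibitem{BBDJS} C.~Brav, V.~Bussi, D.~Dupont, D.~Joyce and B.~Szendr\H{o}i, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. \textbf{11} (2015), 85--151.

\bibitem{Bri} T.~Bridgeland, \emph{Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. \textbf{24} (2011), 969--998.

\bibitem{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001), 535--554.

\bibitem{BCY} J.~Bryan, C.~Cadman and B.~Young, \emph{The orbifold topological vertex}, Adv. Math. \textbf{229} (2012), 531--595.

\bibitem{BS} J.~Bryan and D.~Steinberg, \emph{Curve counting invariants for crepant resolutions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 1583--1619.

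\bibitem{BDIKP} C.~Bu, B.~Davison, A.~Ib\'a\~nez N\'u\~nez, T.~Kinjo and T.~P\u{a}durariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem{Cal} J.~Calabrese, \emph{On the crepant resolution conjecture for Donaldson--Thomas invariants}, J. Algebraic Geom. \textbf{25} (2016), 1--18.

\bibitem{CT} J.-C. Chen and H.-H. Tseng, \emph{A note on derived McKay correspondence}, Math. Res. Lett. \textbf{15} (2008), 435--445.

\bibitem{CKM} I.~Ciocan-Fontanine, B.~Kim and D.~Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. \textbf{75} (2014), 17--47.

\bibitem{DM} B.~Davison and S.~Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. \textbf{221} (2020), 777--871.

\bibitem{DR} B.~Davison and A.~T. Ricolfi, \emph{The local motivic DT/PT correspondence}, J. Lond. Math. Soc. \textbf{104} (2021), 1384--1432.

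\bibitem{DW} H.~Derksen and J.~Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. \textbf{13} (2000), 467--479.

\bibitem{Des} P.~Descombes, \emph{Hyperbolic localization in Donaldson--Thomas theory}, preprint, 2025.

\bibitem{DG} V.~Drinfeld and D.~Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. \textbf{3} (2015), 19--125.

\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{JU} D.~Joyce and M.~Upmeier, \emph{Orientation data for moduli spaces of coherent sheaves over Calabi--Yau 3-folds}, Adv. Math. \textbf{381} (2021), 107627.

\bibitem{King} A.~D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

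\bibitem{KPS} T.~Kinjo, H.~Park and P.~Safronov, \emph{Cohomological Hall algebras for 3-Calabi--Yau categories}, arXiv:2406.12838.

\bibitem{MN} A.~Morrison and K.~Nagao, \emph{Motivic Donaldson--Thomas invariants of small crepant resolutions}, Algebra Number Theory \textbf{9} (2015), 767--813.

\bibitem{Moz} S.~Mozgovoy, \emph{Motivic Donaldson--Thomas invariants and McKay correspondence}, arXiv:1107.6044.

\bibitem{Nir} F.~Nironi, \emph{Moduli spaces of semistable sheaves on projective Deligne--Mumford stacks}, arXiv:0811.1949.

\bibitem{OS} M.~Olsson and J.~Starr, \emph{Quot functors for Deligne--Mumford stacks}, Comm. Algebra \textbf{31} (2003), 4069--4096.

\bibitem{PT} R.~Pandharipande and R.~P. Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. \textbf{178} (2009), 407--447.

\bibitem{PTVV} T.~Pantev, B.~To\"en, M.~Vaqui\'e and G.~Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{117} (2013), 271--328.

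\bibitem{SvdB} A.~Schofield and M.~Van den Bergh, \emph{Semi-invariants of quivers for arbitrary dimension vectors}, Indag. Math. \textbf{12} (2001), 125--138.

\bibitem{Toda} Y.~Toda, \emph{Curve counting theories via stable objects I. DT/PT correspondence}, J. Amer. Math. Soc. \textbf{23} (2010), 1119--1157.

\end{thebibliography}

\end{document}
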